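\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\ov}{\overline}
\newcommand{\sums}{\sideset{}{^\star}\sum}

\begin{document}
\title[Uniform subconvexity for $GL(3)\times GL(2)$]{Subconvexity for $GL(3)\times GL(2)$ $L$-functions, uniformly in the level, the weight and $t$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a fixed Hecke--Maass cusp form for $SL(3,\Z)$, and let $f$ be a holomorphic newform of level $M$, weight $k$ and trivial nebentypus. We prove that $L(1/2+it,\pi\times f)\ll M^{3/4-1/81+\epsilon}(k+|t|)^{9/7+\epsilon}$. This is subconvex in the full analytic conductor, with no relation between $M$, $k$ and $t$ and no condition on the factorisation of $M$.
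\end{abstract}
\maketitle

\section{Introduction}
We study the subconvexity problem for $L(s,\pi\times f)$ when the $GL(3)$ form $\pi$ is fixed, while the $GL(2)$ form $f$ and the point $s$ vary together. For $f$ of level one, Munshi \cite{Mu} broke convexity in the $t$-aspect by the delta method, and Kumar \cite{Ku} did so in the spectral aspect. Lin--Sun \cite{LS} and Huang \cite{Hu} obtained the exponent $27/20$ in place of the convexity exponent $3/2$. Han \cite{Han} recently reached $9/7$ for Maass forms at $t=0$. Much less is known when the level grows. For holomorphic $f$ of fixed weight and level $M=p_1p_2$, with primes $p_2<p_1$, Harun, Kumar and Singh \cite{HKS} proved
\begin{equation}\label{old}
L(1/2+it,\pi\times f)\ll M^{3/4+\epsilon}(1+|t|)^{27/20+\epsilon}(p_1/p_2)^{3/40}.
\end{equation}
This is subconvex only for $p_1<p_2t^2$, and it saves nothing in the level. We remove the restrictions on $M$ and $t$ and lower both exponents.

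\begin{theorem}\label{main}
Let $\pi$ be a Hecke--Maass cusp form for $SL(3,\Z)$. Let $f$ be a holomorphic newform of weight $k\ge2$ for $\Gamma_0(M)$ with trivial nebentypus, where $M\ge 1$ is any integer. Then for all real $t$ and all $\epsilon>0$,
\[
L(1/2+it,\pi\times f)\ll_{\pi,\epsilon}M^{\frac34-\frac1{81}+\epsilon}\,(k+|t|)^{\frac97+\epsilon}.
\]
In particular $L(1/2+it,\pi\times f)\ll_{\pi,\epsilon}\mathcal Q^{1/4-1/243+\epsilon}$, where $\mathcal Q=M^3(k+|t|)^6$ is the analytic conductor. If $k+|t|\ge M^{1/2}$, the exponent $3/4-1/81$ can be replaced by $5/7$.
\end{theorem}

\begin{remark}
The theorem improves \eqref{old} by the factor $M^{1/81}(1+|t|)^{9/140}$ or more, for all $p_1$, $p_2$ and $t$. It includes the pure level aspect, for instance $t=0$ and $M$ prime. For $M=1$ it gives, for holomorphic forms, the uniform bound anticipated in \cite[Remark 1.2]{Han}.
\end{remark}

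The earlier savings in the level that we know of need extra structure or a hypothesis. Blomer \cite{Bl} and Sharma \cite{Sh} treat character twists, Kumar--Munshi--Singh \cite{KMS} let the level of $\pi$ grow with that of $f$, and Khan's result \cite{Kh} for prime level is conditional. Work of Munshi on levels $p^r$, $r\ge3$, is announced in \cite{HKS}.

\medskip
\textbf{Comment on the method.} We use the divisor-switching identity of Duke--Friedlander--Iwaniec \cite{DFI}, and estimate part of it by the large sieve, in the spirit of \cite{CIS}. As Munshi \cite{Mu} observed, the character sum that follows Voronoi summation collapses to an additive character. We make this exact by scaling the modulus with the first index of the $GL(3)$ coefficient, as Han \cite{Han} does. For large $k+|t|$ we also follow Han's $SL(2,\Z)$ parametrisation of the non-zero frequencies. Section \ref{largeT} extends that argument to arbitrary $M$ and $t$.

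For large level we are led to a mean square of Kloosterman sums with varying modulus. Dasgupta--Leung--Young \cite{DLY} bound such sums by reciprocity, Weil's bound and the large sieve. Here that method returns exactly the convexity bound. The new step is Lemma \ref{pos}, which gives one majorant for each auxiliary prime $\ell$. All these majorants involve the same Dirichlet polynomials, so their average over $\ell$ has cancellation. Averaging over an auxiliary level by positivity goes back to Iwaniec \cite{Iw}. We do not treat Maass forms or non-trivial nebentypus. A nebentypus of large conductor would make the dual sum in Section \ref{largeM} too long.

\medskip
\textbf{Notations.} Put
\[
T=k+|t|,\qquad X=MT^2 .
\]
We may assume that $X$ is large. All parameters are bounded by a fixed power of $X$. We write $A\lesssim B$ for $A\ll_{\pi,\epsilon}X^\epsilon B$, and $A\approx B$ for $A\lesssim B\lesssim A$. The notation $j\sim J$ means $J\le j<2J$. Negligible terms, that is, terms $O_A(X^{-A})$ for every $A$, are omitted. The number $\eta>0$ is fixed, and $\epsilon$ is small in terms of it. The letter $W$ denotes a smooth function supported in a fixed compact subset of $(0,\infty)$ with $W^{(i)}\lesssim_i1$. It may change at each occurrence, and suprema include the choice of $W$. There are $\lesssim1$ integers $D\mid M^\infty$ up to any fixed power of $X$.

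\section{Sketch of proof}
Suppose first that $T$ is bounded. The delta method and the two Voronoi formulae turn the $L$-value into roughly
\[
\sum_{m\sim M}\ \sum_{n,q\sim M^{3/4}}\frac{\lambda(m)A(n,1)}{\sqrt{mnq}}\,e\Big(\frac{Mn\bar m}{q}\Big).
\]
We apply reciprocity and Poisson summation in $q$, and merge the dual variable with $n$. By Cauchy's inequality the square of the $L$-value is at most
\[
\mathcal B=\sum_{r\le M}\Big|\sum_{m\sim M}\alpha_m\frac{S(M,r;m)}{\sqrt m}\Big|^2,\qquad \alpha_m=\frac{\lambda(m)}{\sqrt m}.
\]
For $\ell=1$ and for every prime $\ell$ we show that, roughly,
\[
\mathcal B\ll M\ell^2+\ell\sum_{j\le M/\ell}\frac1{\varphi(j)}\sum_{\chi\bmod j}\Big|\sum_m\alpha_m\chi(m)\Big|^2S_\chi(M,M;j\ell).
\]
Weil's bound gives $M^{3/2}$ for the second term, whatever $\ell$ is. Only the Kloosterman sum varies essentially with $\ell\sim L$. An eighth moment estimate shows that its average over $\ell$ saves $L^{1/2}$ for most $\chi$, if $L\le M^{1/9}$. H\"older's inequality costs $L^{1/4}$, so a power saving remains.

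When $T\ge M^{2/5}$ we lower the conductor by a parameter $K$ and apply Cauchy's inequality in $n$ alone. The zero frequency contributes $MX^{3/4}K^{3/2}$ to the square of the $L$-value, and the other frequencies contribute $XT^2/K^2$. Balancing these gives $M^{10/7}T^{18/7}$.

\section{Preliminaries}
\subsection{Hecke eigenvalues}
Let $A(r,n)$ and $\lambda(n)$ be the normalised coefficients of $\pi$ and $f$. Deligne's bound $\lambda_F(n)\ll n^\epsilon$ holds for every holomorphic newform $F$ of weight $k$. Let $\fa$ be the completely multiplicative function for which $\fa(p)$ is the largest modulus of a Satake parameter of $\pi$ at $p$. Then
\begin{equation}\label{hecke}
A(r,n)\ll (rn)^\epsilon\fa(rn),\qquad 1\le\fa(n)\le n^{5/14},\qquad \sum_{n\le x}\frac{\fa(n)^2}{n}\ll x^\epsilon .
\end{equation}
The first bound comes from the Schur polynomial formula and unitarity, and the second is in \cite[Appendix 2]{Kim}. The third follows from $\fa(p)\le2+|A(1,p)|$ and the Rankin--Selberg bound $\sum_p|A(1,p)|^2p^{-1-\epsilon}<\infty$.

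\subsection{Voronoi formulae}
Let $\mu_1,\mu_2,\mu_3$ be the Langlands parameters of $\pi$. For $\iota=0,1$ put
\[
G_\iota(s)=\pi^{-3s}\prod_{i=1}^3\frac{\Gamma((\frac12+s+\mu_i+\iota)/2)}{\Gamma((\frac12-s-\mu_i+\iota)/2)},\qquad
G_f(s)=(2\pi)^{-2s}\frac{\Gamma(k/2+s)}{\Gamma(k/2-s)} .
\]
These have modulus one on $\Re s=0$. In vertical strips, $G_\iota(s)\ll(1+|s|)^{3\Re s}$ for $\Re s\ge0$, and $G_f(s)\ll(k+|s|)^{2\Re s}$ for $\Re s\ge-1+\epsilon$. Let $G_\pm=(G_0\mp iG_1)/2$. For $\phi\in C_c^\infty(0,\infty)$ with Mellin transform $\tilde\phi$, and $\ast\in\{+,-,f\}$, put
\[
\phi_\ast(z)=\frac1{2\pi i}\int_{(0)}G_\ast(s)\tilde\phi(-s)z^{-s}\,ds .
\]

\begin{lemma}\label{vor}
Let $(a,c)=1$ and $q=rc$. If $\chi$ is primitive modulo $D_0$ and $(q,D_0)=1$, then
\begin{multline*}
\sum_n\frac{A(r,n)\chi(n)}{\sqrt n}e\Big(\frac{an}c\Big)\phi(r^2n)\\
=\frac{\varepsilon_\chi\,\chi(qc^2)}{\sqrt q}\sum_\pm\sum_{d\mid q}\sum_n\frac{A(n,d)\bar\chi(\pm d^2n)}{\sqrt n}S\Big(r\bar a,\pm n\ov{D_0^3};\frac qd\Big)\phi_\pm\Big(\frac{d^2n}{(qD_0)^3}\Big).
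\end{multline*}
If $F$ is a newform of weight $k$, level $M'$ and nebentypus $\omega$, and $(c,M')=1$, then
\[
\sum_m\frac{\lambda_F(m)}{\sqrt m}e\Big(-\frac{am}c\Big)\phi(r^2m)=\varepsilon_F\,\omega(c)\sum_m\frac{\ov{\lambda_F(m)}}{\sqrt m}e\Big(\frac{m\ov{aM'}}c\Big)\phi_f\Big(\frac m{M'q^2}\Big).
\]
The constants $\varepsilon_\chi$ and $\varepsilon_F$ have modulus one and depend only on $\chi$ and $F$.
\end{lemma}
\begin{proof}
The second formula is \cite[Theorem A.4]{KMV} in Mellin form. For $D_0=1$ the first is the formula of \cite{MS}, as stated in \cite[Lemma 1]{HKS}, applied to $x^{-1/2}\phi(r^2x)$. In general, expand $\chi(n)$ in the characters $e(a_1n/D_0)$, apply that formula with modulus $cD_0$, and factor the Kloosterman sum. As $\chi$ is primitive, the sum over $a_1$ removes the terms with $(d,D_0)>1$. For the others use $\sum_{a_1}\bar\chi(a_1)S(y\bar a_1,z;D_0)=\mathfrak g(\chi)^2\bar\chi(yz)$, where $\mathfrak g$ is the Gauss sum.
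\end{proof}

\subsection{Mean values}
Let $F$ be a newform of weight $k$ and level $M'$. Let $b,d,r,v$ be positive integers, and let $J,U\ge1$, $Z>0$ and $\xi\in\mathbb R$. Put $E=\sqrt{M'}(k+|\xi|+U)$ and
\begin{equation}\label{alpha}
\alpha_m=\mathbf 1_{(m,b)=1}\frac{\lambda_F(dm)}{m^{1/2-i\xi}}W\Big(\frac mZ\Big),\qquad
\beta_m=\mathbf 1_{(m,b)=1}\frac{A(r,dm)}{\fa(rd)\sqrt m}W\Big(\frac mZ\Big).
\end{equation}
Write
\[
\hat\alpha(\chi,\tau)=\sum_m\alpha_m\chi(m)m^{i\tau},\qquad
\mathcal V(\alpha;j)=\sum_{a\bmod j}\int_{-U}^U\Big|\sum_{m\equiv a\,(j)}\alpha_mm^{i\tau}\Big|^2d\tau .
\]

\begin{lemma}\label{mean}
With $\star$ denoting primitive characters, we have
\begin{gather}
\sum_{j\le J,\ v\mid j}\ \sums_{\chi\bmod j}\int_{-U}^U|\hat\alpha(\chi,\tau)|^2d\tau\lesssim\frac{J^2U}v+\min\{Z,JE\},\label{m2}\\
\sum_{j\le J}\ \sums_{\chi\bmod j}\int_{-U}^U|\hat\alpha(\chi,\tau)|^4d\tau\lesssim J^2U+Z^2,\label{m4}\\
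\sum_{j\le J}\mathcal V(\alpha;vj)\lesssim JU+E,\qquad
\sum_{j\le J}\mathcal V(\beta;vj)\lesssim U\big(J+\min\{Z^{1/3},(vJU)^{1/2}\}\big).\label{bdh}
\end{gather}
\end{lemma}
\begin{proof}
Reduced fractions whose denominators are at most $J$ and divisible by $v$ are $v/J^2$ apart. So Gallagher's large sieve \cite{Ga} bounds the left side of \eqref{m2}, for any sequence of length $O(Z)$, by $O((J^2U/v+Z)\|\alpha\|_2^2)$. This gives \eqref{m2} with $Z$. Applied to $\alpha*\alpha$ it gives \eqref{m4}.

The series $\sum_{(m,b)=1}\lambda_F(dm)\chi(m)m^{-s}$ is $L(s,F\otimes\chi)$ times a finite Euler product that is $\lesssim1$ for $\Re s\ge1/2$. By Mellin inversion we may therefore replace $\hat\alpha$ by values of $L(s,F\otimes\chi)$ on the critical line. Their analytic conductor is $\lesssim(JE)^2$. We use the approximate functional equation \cite[Theorem 5.3]{IK}, separate its weight by Mellin inversion, and fix the part of the summation variable that divides $M'^\infty$. This leaves Dirichlet polynomials in $\chi(m)m^{i\tau}$ of length $\lesssim JE$, and the large sieve completes \eqref{m2}. By \eqref{hecke}, the same proof gives \eqref{m2} for $\beta$, with $(JU)^{3/2}$ in place of $JE$.

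For \eqref{bdh}, consider the moduli $vj\sim J_1$, where $J_1\le vJ$. Sort the classes $a$ by $g=(a,vj)$ and expand in characters modulo $vj/g$. If $j^*$ is the conductor and $vj=j^*j'$, then $g\mid j'$ and $v/(v,j')$ divides $j^*$. For fixed $g$ and $j'$ we obtain sequences of the form \eqref{alpha}. In the case of $\beta$ the total is
\[
\lesssim\frac1{J_1}\sum_{j'\le2J_1}\fa(j')^2\Big(\frac{J_1^2U\,(v,j')}{j'^2v}+\min\Big\{Z,\Big(\frac{J_1U}{j'}\Big)^{3/2}\Big\}\Big).
\]
Now use $\min\{Z,y^{3/2}\}\le y\min\{Z^{1/3},y^{1/2}\}$ and \eqref{hecke}. In the case of $\alpha$ the minimum is replaced by $J_1E/j'$.
\end{proof}

\subsection{Exponential integrals and sums}
\begin{lemma}\label{sp}
Let $\psi$ be real and smooth on a fixed neighbourhood of a fixed box in $\mathbb R^n$. Suppose that its derivatives of each order $\ge2$ are $O(1)$ and that $|\nabla\psi|+|\det\psi''|\gg1$. For smooth $w$ supported in the box and $U\ge1$, we have $\int we^{iU\psi}\ll U^{-n/2}\|w\|_{C^{n_0}}$, with $n_0$ depending only on $n$.
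\end{lemma}
\begin{proof}
See \cite[Chapter VIII, \S2]{St}. The proof of \cite[Lemma 2.9]{Han} gives the uniformity, in any dimension.
\end{proof}

\begin{lemma}\label{AS}
Let $F$ be a Laurent polynomial in $n$ variables over $\mathbb F_p$ whose Newton polytope $\Delta$ has the origin in its interior. Suppose that, for each proper face of $\Delta$, the part of $F$ supported on that face has no critical point in $(\ov{\mathbb F}_p^\times)^n$. Then
\[
\Big|\sum_{x\in(\mathbb F_p^\times)^n}e(F(x)/p)\Big|\le n!\operatorname{vol}(\Delta)\,p^{n/2}.
\]
\end{lemma}
\begin{proof}
See \cite{AS} and \cite[Theorem 1.3]{DL}.
\end{proof}

\section{Set-up}
\subsection{Approximate functional equation}
We have
\[
L(s,\pi\times f)=\sum_{(r,M)=1}\sum_nA(r,n)\lambda(n)(r^2n)^{-s},
\]
and the analytic conductor at $1/2+it$ is $\asymp X^3$. By \cite[Theorem 5.3, Proposition 5.4]{IK},
\begin{equation}\label{afe}
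|L(1/2+it,\pi\times f)|^2\lesssim X+\sup_{X\le N\lesssim X^{3/2}}N|S(N)|^2,
\end{equation}
where
\[
S(N)=\sum_{(r,M)=1}\sum_n\frac{A(r,n)\lambda(n)}{(r^2n)^{1+it}}W\Big(\frac{r^2n}N\Big).
\]
For $N<X$ we used the trivial bound $S(N)\lesssim1$.

\subsection{Applying the delta method}
For $C\gg1$, $D\mid M^\infty$ and $U\ge1$, define
\begin{multline*}
\cS(C,D,U)=\sum_{(rc,M)=1}\frac1rW\Big(\frac{rc}C\Big)\int W_0\Big(\frac\nu U\Big)\\
\times\sum_{n\equiv m\,(cD)}\frac{A(r,n)\lambda(m)}{\sqrt{nm}\,(r^2m)^{it}}\Big(\frac nm\Big)^{i\nu}W\Big(\frac{r^2n}N\Big)W\Big(\frac{r^2m}N\Big)\,d\nu .
\end{multline*}
Here $W_0(x)=W(\pm x)$. When $U=1$ we also allow the support of $W_0$ to be a bounded interval containing $0$.

\begin{lemma}\label{delta}
Let $1\le P,K\le X$.
\begin{enumerate}
\item[(a)] If $Q=\sqrt{NP}$, then
\[
QS(N)\lesssim1+\sup_{U\lesssim1}|\cS(Q,1,U)|+\sup_{C\ll N/Q,\ D,\ U}\frac{|\cS(C,D,U)|}U .
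\]
\item[(b)] If $Q=\sqrt{N/K}$, then $QS(N)\lesssim1+\sup|\cS(C,D,U)|/(KY)$, where $Y=Q/(CD)$ and the supremum is over $Y\gg1$ and $U\lesssim KY$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $M_*=M$ and $K=1$ in (a), and $M_*=1$ in (b). Fix $w\in C_c^\infty(1,2)$ with integral one, and put
\[
\Lambda_r=\sum_{(c,M_*)=1}w\Big(\frac{rc}Q\Big)=\frac{\varphi(M_*)}{M_*}\frac Qr+O(M^\epsilon).
\]
M\"obius inversion and passage to the complementary divisor give, for $h\in\Z$,
\begin{equation}\label{dfi}
\Lambda_r\mathbf 1_{h=0}=\sum_{c\mid h,\ (c,M_*)=1}w\Big(\frac{rc}Q\Big)-\sum_{v\mid M_*}\mu(v)\sum_{c:\ vc\mid h}w\Big(\frac{r|h|}{cQ}\Big).
\end{equation}
Put $h=n-m$, $x=r^2n$ and $y=r^2m$. Multiply \eqref{dfi} by
\[
\frac{A(r,n)\lambda(m)}{r\sqrt{nm}\,y^{it}}W(x/N)\,w_1(y/N)\,w_2(K\log(x/y)),
\]
where $w_1,w_2$ are fixed cutoffs with $w_1=1$ on the support of $W$ and $w_2(0)=1$. Sum over $n$, $m$ and $(r,M)=1$. By \eqref{hecke} the left side is $QS(N)\varphi(M_*)/M_*+O(X^\epsilon)$.

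On the right, write the modulus, which is $c$ or $vc$, as $Dc'$ with $D\mid M^\infty$ and $(c',M)=1$. Localise $q=rc'$ smoothly to $q\asymp C$. The weight in the first sum is $w(Dq/Q)$, and there we put $U_0=K$. The weight in the second is $w(v|x-y|/(DqQ))$, and there we put $U_0=vN/(CDQ)$. The second sum vanishes unless $U_0\gg K$. Since $v\mid D$, this forces $C\ll N/(KQ)$.

In both sums the total weight is supported on $\log(x/y)\ll1/U_0$. It varies on the scale $1/U_0$ in $\log(x/y)$, and on the scale $1$ in $\log y$ and $\log q$. Apply Fourier inversion in these three variables, with a dyadic partition in the variable $\nu$ dual to $\log(x/y)$. Each piece is then $\lesssim U_0^{-1}\sup_{U\lesssim U_0}|\cS(C,D,U)|$. This gives (a) and (b).
\end{proof}

\begin{lemma}\label{triv}
We have
\[
|\cS(C,D,U)|^2\lesssim U\big(C+\min\{X^{1/2},(CDU)^{1/2}\}\big)\big(CU+\sqrt M(T+U)\big).
\]
\end{lemma}
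\begin{proof}
For each $r$ apply Cauchy's inequality in $c$, $\nu$ and the class modulo $cD$, and then \eqref{bdh}. Finally $\sum_r\fa(r)/r\lesssim1$.
\end{proof}

\section{Application of summation formulae}
The next lemma uses the following data. Let $gD_0\mid D$, $g_2\mid D^2$ and $g_3\mid(D/D_0)^3$. Let $\chi$ be primitive modulo $D_0$. Let $F$ be the newform attached to $f\otimes\bar\chi$; its level $M'$ divides $MD_0^2$. Let $d\ge1$ be an integer and $1\ll C_1\le C/d$. Put
\[
u_1=g_2M,\qquad u_2=g_3D_0\cdot\frac{MD_0^2}{M'},\qquad
N_0=\frac{gg_3d(C_1D_0U)^3}N,\qquad M_0=\frac{gg_2dM'(C_1T)^2}N .
\]
Then $D_0\mid u_2\mid M^\infty$, and
\begin{equation}\label{sizes}
\frac{u_1N_0}{u_2M_0C_1}=\frac{U^3}{T^2},\qquad
\frac{u_1N_0}{C_1}\le gg_2\frac{M(CDU)^3}{CN},\qquad M_0\le gg_2\frac{X(CD)^2}N .
\end{equation}
If $D=1$, then $g=g_2=g_3=u_2=1$, $u_1=M$ and $F=f$.

\begin{lemma}\label{dual}
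We have $\cS(C,D,U)\lesssim\sup|\cT|/(\fa(d)\sqrt{gg_2})$, the supremum being over the above data, the sign and $\iota\in\{0,1\}$. Here
\begin{multline*}
\cT=\sum_{n,m}\ \sum_{(q,Mm)=1}\frac{A(n,d)\bar\chi(n)\,\ov{\lambda_F(dm)}\,\chi(q)}{\sqrt{nmq}}\Big(\frac m{q^2}\Big)^{it}e\Big(\pm\frac{u_1n\,\ov{u_2m}}q\Big)W\Big(\frac q{C_1}\Big)\\
\times\int W_0\Big(\frac\nu U\Big)\Big(\frac{u_2mq}{u_1n}\Big)^{i\nu}I_3I_2\,d\nu,
\end{multline*}
where
\begin{align*}
I_3&=\int_{(0)}G_\iota(s+i\nu)\tilde W(-s)\Big(\frac{nU^3C_1^3}{N_0q^3}\Big)^{-s}ds,\\
I_2&=\int_{(0)}G_f(s-it-i\nu)\tilde W(-s)\Big(\frac{mT^2C_1^2}{M_0q^2}\Big)^{-s}ds .
\end{align*}
\end{lemma}
\begin{proof}
First we treat the congruence modulo $D$, by writing
\[
\mathbf 1_{D\mid n-m}=\sum_{g\mid(D,n,m)}\frac1{\varphi(D/g)}\sum_{\psi\bmod D/g}\psi(n/g)\bar\psi(m/g).
\]
Let $\chi$ modulo $D_0$ induce $\psi$. The quotient of the Dirichlet series of $A(r,gn)\psi(n)$ and $A(r,n)\chi(n)$ is a product over $p\mid D$ of polynomials in $p^{-s}$ of degree at most three. These are constant for $p\mid D_0$ and independent of $r$. So $A(r,gn)\psi(n)$ is a linear combination of the sequences $A(r,n/g_3)\chi(n/g_3)$, with coefficients $\lesssim\fa(gg_3)\le\sqrt{gg_3}$. Likewise $\lambda(gm)\bar\psi(m)$ is a combination of the $\lambda_F(m/g_2)$, with coefficients $\lesssim1$. There are at most $D_0$ choices of $\chi$. Including the factor from $1/\sqrt{nm}$, the total weight of given $g,g_2,g_3,D_0$ is
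\[
\lesssim\frac{gD_0}{D}\cdot\frac{\sqrt{gg_3}}{g\sqrt{g_2g_3}}\le\frac1{\sqrt{gg_2}} .
\]

Next detect $g_3n\equiv g_2m\pmod c$ by additive characters, and put the fractions in lowest terms by cancelling a factor $l$. The result is $C^{-1}\sum_l\sum_{r,c}W(lrc/C)\sum^\star_{a\bmod c}$ applied to the product of the two sums in Lemma \ref{vor}, taken at $ag_3/c$ and $ag_2/c$. We apply that lemma. Since $\omega(c)=\bar\chi(c)^2$, the dual expression depends on $(r,c,a)$ only through $q=rc$ and $b=r\bar a$. For fixed $q$, the variable $b$ runs once through all classes modulo $q$. Opening the Kloosterman sum gives
\[
\sum_{b\bmod q}S\Big(b\bar g_3,\pm n\ov{D_0^3};\frac qd\Big)e\Big(\frac{bm\ov{g_2M'}}q\Big)=q\,\mathbf 1_{(m,q)=d}\ e\Big(\mp\frac{u_1n\,\ov{u_2m/d}}{q/d}\Big).
\]
Replace $(m,q)$ by $(dm,dq)$, put $C_1=C/(dl)$, and translate $s$ by $i\nu$ in $\phi_\pm$ and by $-i(t+\nu)$ in $\phi_f$. The terms with given $d,l$ contribute $O(|\cT|/(dl))$. Finally $\sum_{d,l}\fa(d)/(dl)\lesssim1$.
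\end{proof}

\section{Cauchy--Schwarz and Poisson for large $T$}\label{largeT}
We estimate $\cT$ under the assumption
\begin{equation}\label{Urange}
X^{\eta/2}\le U\le TX^{-\eta/2}.
\end{equation}
Truncate $I_3$ and $I_2$ at $|\Im s|\le X^\epsilon$. For bounded $\Re s$ the gamma factors then have no poles, and their sizes are $U^{3\Re s}$ and $T^{2\Re s}$. Moving the contours in either direction restricts us to $n\approx N_0$ and $m\approx M_0$. We localise $n$ and $m$ dyadically and fix both variables $s$ on the imaginary axis. The $\nu$-integral becomes $\Phi(u_2mq/(u_1n))$, where
\[
\Phi(z)=\int W_0(\nu/U)e^{i\vartheta(\nu)}z^{i\nu}d\nu .
\]
By Stirling's formula, $\vartheta$ is real, $\vartheta''(\nu)=3/\nu+o(1/U)$, and $\vartheta^{(i)}(\nu)\ll U^{1-i}$ for $i\ge2$.

Remove the condition $(q,M)=1$ by M\"obius inversion and apply Cauchy's inequality in $n$. By positivity we may let $u_1n$ run through all integers of its size. Thus $|\cT|^2\lesssim\fa(d)^2\sup\Omega$, where
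\[
\Omega=\sum_nW\Big(\frac n{N_1}\Big)\bigg|\sum_{\substack{m,q,\ v\mid q\\(q,u_2m)=1}}\frac{\alpha_m\chi(q)}{q^{1/2+2it}}W\Big(\frac q{C_1}\Big)e\Big(\pm\frac{n\,\ov{u_2m}}q\Big)\Phi\Big(\frac{u_2mq}n\Big)\bigg|^2 .
\]
Here $v\mid M$ is squarefree and coprime to $u_2$, $N_1\approx u_1N_0$, $M_1\approx M_0$, and
\[
\alpha_m=\ov{\lambda_F(dm)}\,m^{-1/2+it}W(m/M_1).
\]

Open the square and apply Poisson summation in $n$. We obtain a sum over
\[
h\equiv q'\,\ov{u_2m}-q\,\ov{u_2m'}\pmod{qq'},
\]
with inverses modulo $q$ and $q'$ respectively, of the integrals
\[
\mathcal I=\int W\Big(\frac x{N_1}\Big)\Phi\Big(\frac{u_2mq}x\Big)\ov{\Phi\Big(\frac{u_2m'q'}x\Big)}e\Big(\pm\frac{hx}{qq'}\Big)dx .
\]
By Plancherel's theorem $\mathcal I\lesssim N_1U$.

Following \cite{Han}, complete the primitive columns $(u_2m,q)^{\mathsf T}$ and $(u_2m',q')^{\mathsf T}$ to matrices in $SL(2,\Z)$. One finds that the admissible $h$ are exactly the lower left entries of the matrices in $SL(2,\Z)$ that take the first column to the second, each occurring once. Their upper right entries are divisible by $u_2$, because $(q,u_2)=1$. So we are summing over $(m,q)$ and over $\gamma=(a,b,j,h)\in\Z^4$ with
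\begin{equation}\label{matrix}
m'=am+jq,\qquad q'=hu_2m+bq,\qquad ab-u_2jh=1,\qquad v\mid h .
\end{equation}
The factor $\chi(q)\bar\chi(q')=\bar\chi(b)$ depends only on $\gamma$. Put
\[
B=\frac{|h|u_2M_1}{C_1},\qquad \Theta=\frac{|h|N_1}{C_1^2}\approx\frac{BU^3}{T^2},
\]
where we used \eqref{sizes}. Integration by parts restricts us to $\Theta\lesssim U$, that is, to $B\lesssim T^2/U^2$. From $bq=q'-hu_2m$ and $aq'=q+hu_2m'$ we get $a,b\ll1+B$. If $B\ge c_0$ for a large constant $c_0$, then $|a|\asymp|b|\asymp B$, $|j|\asymp BM_1/C_1$, and
\begin{equation}\label{qq}
q=(m'-am)/j,\qquad q'=(bm'-m)/j .
\end{equation}

\subsection{Analysis of the integral transform}
\begin{lemma}\label{kernel}
Fix $\gamma$ with $B\ge c_0$. For real $m,m'\asymp M_1$, with $q,q'$ given by \eqref{qq},
\[
\frac{W(q/C_1)\ov{W(q'/C_1)}}{\sqrt{qq'}}\Big(\frac{q'}q\Big)^{2it}\mathcal I=\frac{N_1}{C_1}\iint\kappa(\tau,\tau')\Big(\frac{m'}m\Big)^{i(2t+\tau)}m^{i\tau'}d\tau\,d\tau' .
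\]
The integral may be restricted to $\tau\lesssim U+T/B$ and $\tau'\lesssim1$. We have $\kappa\lesssim1+\Theta$, and $\kappa\lesssim1$ if $B\ge X^\epsilon T/U$.
\end{lemma}
\begin{proof}
Put $m'/m=e^\zeta$ and $x=qq'N_1e^y/C_1^2$, and open both factors $\Phi$. By \eqref{qq}, the ratios $m/q'$, $m'/q$ and $q'/q$ depend only on $\zeta$. Hence the left side is $(N_1/C_1)e^{2it\zeta}$ times an integral over $\nu,\nu',y$. Up to a constant and terms linear in $\nu,\nu'$, its phase is
\[
\Psi=\vartheta(\nu)-\vartheta(\nu')-(\nu-\nu')y-(\nu+\nu')\zeta\pm2\pi\Theta e^y+\mathcal E,
\]
where
\[
\mathcal E=(2t-\nu)\log(1-e^{-\zeta}/b)-(2t-\nu')\log(1-e^\zeta/a).
\]
Write $\nu=Ux_1$ and $\nu'=Ux_2$, and insert cutoffs in $m$ and $m'$. The amplitude has bounded support and derivatives $\lesssim1$ in $x_1,x_2,y,\zeta,\log(m/M_1)$. All derivatives of $\mathcal E$ are $O(T/B)$, and $\Psi$ does not involve $m$. Let $\kappa$ be the Fourier transform in $\zeta$ and $\log m$. Integration by parts gives the ranges of $\tau$ and $\tau'$.

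The $y$-integral forces $\nu-\nu'\lesssim1+\Theta$. With $\nu-\nu'$ fixed, the $\nu$-integral then forces $\log(m'q'/(mq))\lesssim(1+\Theta)/U$. This logarithm has $\zeta$-derivative $2+O(1/B)$, so $\zeta$ lies in a set of measure $\lesssim(1+\Theta)/U$. For each $\zeta$ the triple integral is $\lesssim U$ by Plancherel. Hence $\kappa\lesssim1+\Theta$.

Now let $B\ge X^\epsilon T/U$. We may assume $\Theta\ll U$, for otherwise the $y$-integral is negligible. Put $\psi=(\Psi-\tau\zeta)/U$ and $\varrho=\pm2\pi\Theta e^y/U$. In the variables $(x_1,x_2,y,\zeta)$,
\[
\det\psi''=\det\begin{pmatrix}3/x_1&0&-1&-1\\0&-3/x_2&1&-1\\-1&1&\varrho&0\\-1&-1&0&0\end{pmatrix}+o(1)=4+\frac{3\varrho(x_1-x_2)}{x_1x_2}+o(1).
\]
Also $\partial_y\psi=\varrho-(x_1-x_2)$ and $x_1x_2>0$. So $|\nabla\psi|+|\det\psi''|\gg1$, and Lemma \ref{sp} gives $\kappa\lesssim U^2\cdot U^{-2}=1$.
\end{proof}

\subsection{Estimates for the zero and non-zero frequencies}
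\begin{lemma}\label{Omega}
Assume \eqref{Urange} and put $E=\sqrt{M'}\,T$. Then
\[
\Omega\lesssim N_1U+\frac{N_1E}{C_1}+\frac{C_1^2U^4}{T^2}+M_1\Big(T^2+\frac{U^4}T\Big)+C_1E\Big(U+\frac{U^4}{T^2}\Big).
\]
\end{lemma}
\begin{proof}
If $h=0$, then $q=q'$ and $m\equiv m'\pmod q$. By Plancherel and \eqref{bdh}, these terms contribute
\[
\lesssim\frac{N_1}{C_1}\sum_{q\ll C_1}\mathcal V(\alpha;q)\lesssim N_1U+\frac{N_1E}{C_1}.
\]

Suppose $0<B<c_0$. Each $\gamma$ contributes $\lesssim N_1U$ trivially. Since $a,b\ll1$, there are $O(1)$ choices with $j\ne0$ and $O(C_1/(u_2M_1))$ choices with $j=0$. By \eqref{sizes} the total is $\lesssim N_1U+C_1^2U^4/T^2$.

Now take a dyadic range of $B\ge c_0$ and fix $\gamma$. Detect $(q,u_2m)=1$ by the M\"obius function, separately for the primes dividing $u_2$ and for the others. This replaces $(m,q,m')$ by $(lm,lq,lm')$ and leaves one condition $v_1\mid q$. Here $v_1\mid M$ depends only on $v$ and the M\"obius variables, and $v_1\mid u_2h$. By \eqref{matrix} the sum is then over
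\[
m'\equiv am\pmod{jv_1},\qquad (a,jv_1)=1 .
\]
Insert Lemma \ref{kernel} and apply Cauchy's inequality to the residue classes. The sum is $\lesssim(N_1/C_1)\|\kappa\|_\infty\,l^{-1}\mathcal V(\alpha';|j|v_1)$. Here $\alpha'$ has the form \eqref{alpha} with $\xi=-t$, it does not depend on $\gamma$, and the integral in $\mathcal V$ has length $\lesssim U+T/B$.

For each $j$ there are $\lesssim BC_1/(u_2M_1)$ choices of $(h,a,b)$, by the divisor bound. So \eqref{bdh} and \eqref{sizes} bound this range by
\[
\frac{N_1B}{u_2M_1}\|\kappa\|_\infty\Big(\frac{BM_1}{C_1}\Big(U+\frac TB\Big)+E\Big)\approx\frac{BU^3}{T^2}\|\kappa\|_\infty\big(M_1(BU+T)+C_1E\big).
\]
For $X^\epsilon T/U\le B\lesssim T^2/U^2$ this is $\lesssim M_1T^2+C_1EU$. For smaller $B$ we have $\kappa\lesssim1+U^2/T$, and it is $\lesssim(U^2/T)(1+U^2/T)(M_1T+C_1E)$. Both are admissible.
\end{proof}

\begin{lemma}\label{boundT}
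Let $1\le P\le X^{1/8}$, $PX^\eta\le K\le T^{3/4}$ and $KP\le TX^{-\eta}$. Then
\[
N|S(N)|^2\lesssim\frac{X^{3/2}}{P^2}+MX^{3/4}K^{3/2}+\frac{XT^2}{K^2}.
\]
\end{lemma}
\begin{proof}
Let $Q=\sqrt{N/K}\lesssim X^{3/4}K^{-1/2}$. By Lemma \ref{delta}(b) it suffices to bound the quantity $|\cS(C,D,U)|^2/(KY^2)$. Note that $X^{5/4}\le X^{3/2}/P^2$.

If $CU\le KYQ/P$, we use Lemma \ref{triv} and $CDU\lesssim KQ$. They give
\[
K\Big(\frac QP+\sqrt{KQ}\Big)\Big(\frac QP+\frac{\sqrt X}K\Big)\lesssim\frac N{P^2}+\frac{(NK)^{3/4}}P+X^{5/4}\ll\frac N{P^2}+N^{1/2}K^{3/2}+X^{5/4}.
\]
Otherwise $U>KY^2D/P$. Then $DY\lesssim P$ and $K/P\ll U\lesssim KP$, so \eqref{Urange} holds. By \eqref{sizes},
\[
\frac{N_1}{gg_2C_1}\lesssim MK^2DY,\qquad \frac{M_1}{gg_2}\lesssim\frac X{KY^2},\qquad C_1\le\frac Q{DY},\qquad E\le D\sqrt X .
\]
We also have $U\lesssim KY$ and $U\le T$. Lemmas \ref{dual} and \ref{Omega} therefore give
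\[
MK^2Q+MKP^2\sqrt X+MK^2\sqrt X+\Big(\frac{XT^2}{K^2}+\frac{XK^2}T\Big)+Q\sqrt X\Big(1+\frac{K^2}T\Big).
\]
The first three terms are $\lesssim MX^{3/4}K^{3/2}$. The fourth is $\ll XT^2/K^2$. The last is $\lesssim X^{5/4}+MX^{3/4}K^{3/2}$.
\end{proof}

\section{Estimates for character sums}
We now prepare for large level. For a character $\chi$ whose modulus divides $c$, put
\[
S_\chi(y;c)=\sums_{x\bmod c}\chi(x)\,e\Big(\frac{y(x+\bar x)}c\Big).
\]
Let $j^\sharp$ be the product of the prime powers $p^a\Vert j$ with $a\ge2$ or $p\mid M$, and put
\[
\fb(j)=\sqrt{j^\sharp}\prod_{p\mid j^\sharp,\ p\nmid M}p^{-1}.
\]
Summing over the possible values $j_1\le X^{O(1)}$ of $j^\sharp$, Rankin's trick gives
\begin{equation}\label{rankin}
\sum_{j_1}\fb(j_1)j_1^{-1/2}\lesssim1 .
\end{equation}
Either let $L=1$ and $\mathcal L=\{1\}$, or let $X^\eta\le L\le X$ and let $\mathcal L$ be the set of primes $\ell\sim L$ not dividing $M$. For $u\mid M$, $\chi$ modulo $j$, and coefficients $\kappa_{j,\ell}\lesssim1$ independent of $\chi$, put
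\begin{equation}\label{V}
V_j(\chi)=\frac1{|\mathcal L|}\sum_{\ell\in\mathcal L}\kappa_{j,\ell}\frac{S_\chi(u;j\ell)}{\sqrt{j\ell}} .
\end{equation}

\begin{lemma}\label{eighth}
We have $V_j(\chi)\lesssim\fb(j)$. If $L>1$, then for each $j_1$,
\[
\frac1J\sum_{j\sim J,\ j^\sharp=j_1}\ \sum_{\chi\bmod j}|V_j(\chi)|^8\lesssim\fb(j_1)^8J\big(L^{-4}+J^{-1/2}\big).
\]
\end{lemma}
\begin{proof}
Let $p\nmid y$. Weil's bound gives $|S_\chi(y;p)|\le2\sqrt p$. For $a\ge2$, replace $x$ by $x(1+p^{a-1}z)$ and average over $z$. Only those $x$ survive for which $y(x-\bar x)$ lies in one class modulo $p$, so $|S_\chi(y;p^a)|\le2p^{a-1}$. With the trivial bound at $p\mid M$, we get $S_\chi(u;c)\lesssim\sqrt c\,\fb(c)$. The primes $\ell\mid j$ contribute $\lesssim\fb(j)L^{-1/2}$ to \eqref{V}, because $\fb(j\ell)\le\sqrt\ell\,\fb(j)$. This is admissible in both claims. For $\ell\nmid j$,
\[
S_\chi(u;j\ell)=S(u\bar j,u\bar j;\ell)\,S_\chi(u\bar\ell;j).
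\]
The first factor is $O(\sqrt\ell)$ and independent of $\chi$. The first claim follows.

Since $\ov{S_\chi(y;j)}=S_\chi(-y;j)$, expanding the eighth power leads to
\[
H=\frac1{\varphi(j)}\sum_{\chi\bmod j}\prod_{i=1}^8\frac{S_\chi(\pm u\bar\ell_i;j)}{\sqrt j}.
\]
This is a product of local factors at $p^a\Vert j$, each $O(\fb(p^a)^8)$. At $p\mid j/j_1$ the factor is
\[
p^{-4}\sum_{x_1\cdots x_8=1}e\Big(\frac1p\sum_{i=1}^8y_i(x_i+x_i^{-1})\Big),
\]
where $y_i=\pm y\bar\ell_i$ for some $y\in\mathbb F_p^\times$.

We apply Lemma \ref{AS} on the seven-dimensional torus $x_1\cdots x_8=1$. A proper face is cut out by a vector $(t_i)$ with $\sum t_i=0$ and $\max|t_i|=1$. Its polynomial is $\sum_{I}y_ix_i+\sum_{I'}y_ix_i^{-1}$, where $I=\{i:t_i=1\}$ and $I'=\{i:t_i=-1\}$. At a critical point the eight derivatives $x_i\partial_i$ of this polynomial have a common value. That value is non-zero, so $I\cup I'$ contains every index, and then $|I|=|I'|=4$. The relation $\prod x_i=1$ now gives $\prod_Iy_i=\prod_{I'}y_i$. Hence the local factor is $O(p^{-1/2})$ unless $p$ divides
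\[
\mathcal D=\prod_{|I|=4}\Big(\prod_{i\in I}\ell_i^2-\prod_{i\notin I}\ell_i^2\Big).
\]
There are $O(|\mathcal L|^4)$ tuples with $\mathcal D=0$, and for them we use $H\lesssim\fb(j_1)^8$. For the others $H\lesssim\fb(j_1)^8(j_2,\mathcal D)^{1/2}j_2^{-1/2}$ with $j_2=j/j_1$. The sum of this over $j_2\le2J$ is $\lesssim\fb(j_1)^8J^{1/2}$.
\end{proof}

\section{A mean square of Kloosterman sums}
Let $u\mid M$ and $R\ge1$, and put
\[
\mathcal B=\sum_{|r|\le R}\Big|\sum_{m\ge1}\alpha_m\frac{S(u,r;m)}{\sqrt m}\Big|^2 .
\]
Fix an even function $w\ge0$ with $w\ge1$ on $[-1,1]$ and $\hat w\in C_c^\infty(\mathbb R)$.

\begin{lemma}\label{pos}
Let $\alpha$ be finitely supported, and let $\ell$ be $1$ or a prime. Then $\mathcal B\le2\ell\,\mathcal G_\ell$, where
\begin{multline*}
\mathcal G_\ell=R\ell\,\hat w(0)\|\alpha\|_2^2+R\sum_{0\ne c\in\ell\Z}\ \sums_{a\bmod c}e\Big(-\frac{u(a+\bar a)}c\Big)\\
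\times\sum_{m'\equiv am\,(c/\ell)}\frac{\alpha_m\bar\alpha_{m'}}{\sqrt{mm'}}\,e\Big(\frac uc\Big(\frac{m'}m+\frac m{m'}\Big)\Big)\hat w\Big(\frac{Rc}{mm'}\Big).
\end{multline*}
\end{lemma}
The point is that the congruence has modulus $c/\ell$ rather than $c$.
\begin{proof}
The group $\Gamma=\Gamma_0(\ell)$ acts on the right on the lattice of rows $\Lambda=\Z\times\ell^{-1}\Z$. For $\mathbf v=(m,x)\in\Lambda$ with $m>0$, put $\phi(\mathbf v)=\alpha_mm^{-1/2}e(ux/m)$. This is invariant under $\mathcal N=\left(\begin{smallmatrix}1&\Z\\0&1\end{smallmatrix}\right)$. Let $\mathbf v,\mathbf v'$ run over such vectors modulo $\mathcal N$, and let $c(\gamma)$ be the lower left entry of $\gamma$. We claim that
\begin{equation}\label{gram}
\mathcal G_\ell=R\sum_{\mathbf v,\mathbf v'}\phi(\mathbf v)\ov{\phi(\mathbf v')}\sum_{\gamma\in\Gamma:\ \mathbf v\gamma=\mathbf v'}\hat w\Big(\frac{Rc(\gamma)}{mm'}\Big).
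\end{equation}
If $c(\gamma)=0$, then $\mathbf v=\mathbf v'$, and there are $m\ell$ classes $x$ for each $m$. This gives the first term. For $c\ne0$, the double cosets of $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ modulo $\mathcal N$ correspond to the units $a$ modulo $c$. We may fix a representative and sum over all $\mathbf v$. Then $x=(m'-am)/c$ and $x'=(dm'-m)/c$. So $x\in\ell^{-1}\Z$ means $m'\equiv am\pmod{c/\ell}$, and
\[
\frac xm-\frac{x'}{m'}=\frac1c\Big(\frac{m'}m+\frac m{m'}-a-d\Big).
\]
This proves \eqref{gram}.

Now split \eqref{gram} into $\Gamma$-orbits. Write an orbit as $(0,1)\sigma\Gamma$ with $\sigma\in SL(2,\mathbb Q)$. The stabiliser of $(0,1)\sigma$ is $\sigma^{-1}\left(\begin{smallmatrix}1&\omega\Z\\0&1\end{smallmatrix}\right)\sigma$ for some $\omega>0$. For $\mathbf v=(0,1)\sigma\gamma_1$ put $\theta(\mathbf v)=\sigma\gamma_1\infty\in\mathbb R/\omega\Z$. As $\gamma$ runs through the matrices taking $\mathbf v$ to $\mathbf v'$, the number $c(\gamma)/(mm')$ runs once through $\theta(\mathbf v)-\theta(\mathbf v')+\omega\Z$. By Poisson summation the orbit contributes
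\[
\frac1\omega\sum_{r\in\omega^{-1}\Z}w\Big(\frac rR\Big)\Big|\sum_{\mathbf v\text{ in the orbit}}\phi(\mathbf v)e(r\theta(\mathbf v))\Big|^2\ \ge\ 0 .
\]
The primitive vectors of $\Z^2$ form at most two orbits. For these we take $\sigma\in SL(2,\Z)$, so that $\omega\in\{1,\ell\}$ and $\theta(m,x)\equiv\bar x/m\pmod 1$. Discard all other orbits and all $r\notin\Z$. The remaining inner sums add up to $\sum_m\alpha_mm^{-1/2}S(u,r;m)$, and Cauchy's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{kloos}
Let $\alpha$ be as in \eqref{alpha} with $F=f$ and $Z=M_1$. Let $B\ge\max\{u,M_1^2/R\}$, and let $L=1$ or $X^\eta\le L\le X$. Then
\[
\mathcal B\lesssim RL^2+\rho B\sqrt R+RL\Big(\frac{B\sqrt M(k+|\xi|)}{M_1}\Big)^{1/2}.
\]
Here $\rho=1$ if $L=1$, and otherwise $\rho=(1+RL^2/B)^{1/8}\big(L^{-1/2}+(RL/M_1^2)^{1/16}\big)$.
\end{lemma}
\begin{proof}
Average Lemma \ref{pos} over $\ell\in\mathcal L$. The first term gives $RL^2$. In the rest write $c=\pm j\ell$ with $j\sim J$ and fix the sign. The support of $\hat w$ gives $JL\ll M_1^2/R\le B$. Put $U=X^\epsilon(1+u/(JL))$, so that $JU\lesssim B/L$.

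Separate $m$ and $m'$ by Fourier inversion in $\log(m'/m)$ and $\log m$. The frequencies are $\ll U$ and $\lesssim1$, and the transform is $O(1/M_1)$. Sort by $g=(m,j)=(m',j)$ and detect the congruence by characters modulo $j/g$. Let $\alpha^{(g)}_m=\sqrt g\,\alpha_{gm}$. The range $j\sim J$ then contributes $\lesssim(RL/M_1)\sqrt{JL}\,\sup\mathcal Y$, where
\[
\mathcal Y=\frac1J\sum_{j\sim J}\sum_{g\mid j}\ \sum_{\chi\bmod j/g}\int_{-U}^U|\hat\alpha^{(g)}(\chi,\tau)|^2\,|V_j(\chi)|\,d\tau .
\]
Here $V_j$ has the form \eqref{V}, with coefficients that may depend on $\tau$.

Restrict to $j^\sharp=j_1$ and to characters of conductor $j^*\sim J^*$. Let $\mathfrak M_2$, $\mathfrak M_4$ and $\mathfrak V$ be the restricted sum with the integrand replaced by $|\hat\alpha^{(g)}|^2$, $|\hat\alpha^{(g)}|^4$ and $|V_j|^8$. Write $j=j^*j'$. Then $g\mid j'$, and $j_1/(j_1,j')$ divides $j^*$. In particular $2J^*(j_1,j')/j_1\ge1$. With $E=\sqrt M(k+|\xi|+U)$, the bound \eqref{m2} gives
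\[
\mathfrak M_2\lesssim\frac1J\sum_{j'\ll J/J^*}\bigg(\frac{J^{*2}U\,(j_1,j')}{j_1}+\sqrt{M_1J^*E}\,\Big(\frac{J^*(j_1,j')}{j_1}\Big)^{1/2}\bigg)\lesssim\frac{J^*U}{j_1}+\Big(\frac{M_1E}{j_1}\Big)^{1/2}.
\]
By \eqref{m4}, $\mathfrak M_4\lesssim J^*U+M_1^2/J^*$. For $L>1$, Lemma \ref{eighth} gives
\[
\mathfrak V\lesssim\fb(j_1)^8JU(L^{-4}+J^{-1/2}).
\]

If $L=1$, or if the second term in the bound for $\mathfrak M_2$ is the larger, we bound the restricted sum by $\fb(j_1)\mathfrak M_2$. Otherwise we use H\"older's inequality and bound it by $\mathfrak M_2^{3/4}\mathfrak M_4^{1/8}\mathfrak V^{1/8}$. The resulting estimate increases with $J^*$. Summing over $j_1$ by \eqref{rankin}, we find for $L>1$ that
\[
\mathcal Y\lesssim\sqrt{M_1E}+\Big(\frac BL\Big)^{7/8}\Big(\frac BL+\frac{M_1^2}J\Big)^{1/8}\big(L^{-1/2}+J^{-1/16}\big).
\]
For $L=1$ we find $\mathcal Y\lesssim\sqrt{M_1E}+B$.

Multiply by $(RL/M_1)\sqrt{JL}$. Since $JLE\lesssim B\sqrt M(k+|\xi|)$, the term $\sqrt{M_1E}$ gives the last term of the lemma. The other term now increases with $J$, and at $J=M_1^2/(RL)$ it equals $\rho B\sqrt R$.
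\end{proof}

\section{Application of Poisson summation for large level}\label{largeM}
\begin{lemma}\label{boundM}
Let $1\le P\le X$ and $M\le B_0\le MT$, and let $L=1$ or $X^\eta\le L\le X$. Then $N|S(N)|^2\lesssim X^{3/2}/P^2+\mathcal H$, where
\[
\mathcal H=\frac{X^2PL^2}{B_0}+\rho_0X\sqrt{B_0}+\frac{X^{7/4}P^{1/2}L}{\sqrt{B_0}}.
\]
Here $\rho_0=1$ if $L=1$, and otherwise $\rho_0=(XPL/B_0)^{1/4}\big(L^{-1/2}+(L/B_0)^{1/16}\big)$.
\end{lemma}
\begin{proof}
We use Lemma \ref{delta}(a) with $Q=\sqrt{NP}$. Note that $\mathcal H\ge X$. By Lemma \ref{triv}, the terms with $C\ll N/Q$ contribute $\lesssim P^{-1}(N/Q+\sqrt X)^2\lesssim X^{3/2}/P^2+X$. By Lemma \ref{dual} it remains to prove
\begin{equation}\label{goal}
|\cT|^2\lesssim\fa(d)^2P\mathcal H\qquad\text{for } C=Q,\ D=1,\ U\lesssim1 .
\end{equation}
In this case $M_0\le XP$ and $N_0\approx C_1M_0/X$.

Moving the contours to the right restricts us to $n\lesssim N_0$ and $m\lesssim M_0$. Localise $n$ and $m\asymp M_1$ dyadically, and put $Y=M_0/M_1\gtrsim1$. Move the contour of $I_2$ to $\Re s=-1+\epsilon$, which gains a factor $1/Y$. Then fix $\nu$ and both variables $s$. By reciprocity,
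\[
e\Big(\pm\frac{Mn\bar m}q\Big)=e\Big(\mp\frac{Mn\bar q}m\Big)e\Big(\pm\frac{Mn}{mq}\Big),\qquad \frac{Mn}{mq}\lesssim Y .
\]
Detect $(q,M)=1$ by M\"obius inversion, writing $q=vq'$ with $v\mid M$ and $(v,m)=1$. Poisson summation in $q'$ modulo $m$ turns the $q'$-sum into $m^{-1}\sum_hS(Mn/v,\mp h;m)\hat\phi(h/m)$, where
\[
\phi(x)=(vx)^{-1/2-2it}\,W(vx/C_1)\,e\big(\pm Mn/(mvx)\big).
\]
Integration by parts restricts us to $h\lesssim vTM_0/C_1$, so that $n|h|\lesssim vM_0^2/(MT)$.

\emph{The zero frequency.} Since $|S(Mn/v,0;m)|\le(m,Mn)$, the terms with $h=0$ contribute to $\cT$
\[
\lesssim\fa(d)Y^{-1}(C_1N_0/M_1)^{1/2}\lesssim\fa(d)Q/\sqrt X\lesssim\fa(d)P^{1/2}X^{1/4}.
\]
This is admissible in \eqref{goal}.

\emph{The non-zero frequencies.} Expand $e(\pm Mn/(mvx))$ in imaginary powers of its argument. The frequencies are $\lesssim Y$. By Cauchy and Plancherel the Mellin transform has $L^1$-norm $\lesssim Y^{1/2}$. For the resulting functions $\phi$ and $y>0$ we use
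\[
\hat\phi(\pm y)=\frac1{2\pi}\int\tilde\phi(\tfrac12+i\tau)\,\Gamma(\tfrac12-i\tau)\,(\pm2\pi iy)^{-1/2+i\tau}d\tau .
\]
Here $\Gamma(\frac12-i\tau)(\pm i)^{i\tau}\ll1$ and $\int|\tilde\phi(\frac12+i\tau)|\,d\tau\lesssim v^{-1/2}$, and only $\tau\lesssim TY$ matters. So these terms are bounded by $\lesssim1$ sums of the form
\[
\frac1{\sqrt{Yv}}\sum_{nh\lesssim vM_0^2/(MT)}\frac{\fa(dn)}{\sqrt{nh}}\bigg|\sum_{(m,v)=1}\frac{\lambda(dm)}{m^{1-i\xi}}W\Big(\frac m{M_1}\Big)S\Big(\frac{Mn}v,\pm h;m\Big)\bigg|,
\]
with $n,h\ge1$ and $\xi\lesssim TY$.

To merge $n$ with $h$ we use, for $u_0=M/v$, the identity
\[
S(u_0n,\pm h;m)=\sum_{\delta_1\mid(u_0,n,m)}\ \sum_{\delta_2\mid(n/\delta_1,h,m/\delta_1)}\mu(\delta_1)\,\delta_1\delta_2\,S\Big(\frac{u_0}{\delta_1},\pm\frac{nh}{\delta_1\delta_2^2};\frac m{\delta_1\delta_2}\Big).
\]
To check it, insert Selberg's identity $S(a,b;m)=\sum_{\delta\mid(a,b,m)}\delta S(1,ab/\delta^2;m/\delta)$ on both sides. It then reduces to the relation $\mathsf T_{u_0n}\mathsf T_h=\sum_{\delta_1\mid(u_0,n)}\mu(\delta_1)\mathsf T_{u_0/\delta_1}(\mathsf T_{n/\delta_1}\mathsf T_h)$ between normalised Hecke operators.

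Put $r=\pm nh/(\delta_1\delta_2^2)$ and apply Cauchy's inequality in $r$. By \eqref{hecke} we obtain
\begin{equation}\label{last}
\lesssim\frac{\fa(d)}{\sqrt{Yv}}\sum_{\delta_1\mid M/v}\ \sum_{\delta_2\ll M_1}\frac{\fa(\delta_1\delta_2)}{\sqrt{\delta_1}\,\delta_2}\,\mathcal B^{1/2}.
\end{equation}
Write $M_2=M_0/(\delta_1\delta_2)\le XP/\delta_1$. In $\mathcal B$ the sequence has length $M_2/Y$. Since $M\le B_0\le MT$, Lemma \ref{kloos} applies with
\[
u=\frac M{v\delta_1},\qquad B=\frac{B_0}{v\delta_1},\qquad R=\frac{X^\epsilon M_2^2}B
\]
(if $R<1$ there are no terms). It gives
\[
\mathcal B\lesssim\frac{M_2^2L^2}B+\rho M_2\sqrt B+\frac{YM_2^{3/2}LX^{1/4}}{\sqrt B},\qquad \rho\lesssim Y^{1/8}(v\delta_1)^{5/16}\rho_0 .
\]
Hence $\mathcal B\lesssim YvP\mathcal H$. Inserting this in \eqref{last} and using \eqref{hecke} proves \eqref{goal}.
\end{proof}

\section{Final estimates}
Put
\[
P=M^{1/81}T^{3/14},\qquad \mathcal Z=X^{3/2}/P^2=M^{3/2-2/81}T^{18/7}.
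\]
By \eqref{afe} we must show that $N|S(N)|^2\lesssim\mathcal Z$. Call the three terms of $\mathcal H$ in Lemma \ref{boundM} $\mathcal H_1,\mathcal H_2,\mathcal H_3$. Since $\mathcal H_1=\mathcal H_3^2/X^{3/2}$, it is enough in the first two cases to check $\mathcal H_2$ and $\mathcal H_3$.

\textbf{Case 1: $T\le M^{1/10}$.} In Lemma \ref{boundM} take $B_0=M$ and $L=M^{1/9}$. Then $\rho_0\ll M^{-2/81}T^{31/56}$, and
\[
\mathcal H_2/\mathcal Z\ll T^{-1/56},\qquad \mathcal H_3/\mathcal Z=M^{-35/324}T^{29/28}\le1 .
\]

\textbf{Case 2: $M^{1/10}\le T\le M^{2/5}$.} In Lemma \ref{boundM} take $L=1$ and
\[
B_0=\min\{MT,\ M^{77/81}T^{8/7}\}\ge M .
\]
Then $\mathcal H_2\le\mathcal Z$, and
\[
\mathcal H_3/\mathcal Z=\max\{M^{-71/324}T^{15/28},\ M^{-7/36}T^{13/28}\}\le1 .
\]

\textbf{Case 3: $T\ge M^{2/5}$.} In Lemma \ref{boundT} take $K=T^{5/7}M^{-5/27}$. Its hypotheses hold because $K/P\ge T^{1/162}$, $KP\le T^{13/14}$ and $T\ge X^{2/9}$. We get
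\[
N|S(N)|^2\lesssim\mathcal Z+(M^{53/36}+M^{37/27})T^{18/7}\ll\mathcal Z .
\]

This proves the first bound of Theorem \ref{main}, and the bound in terms of $\mathcal Q$ follows from it. If $T\ge M^{1/2}$, apply Lemma \ref{boundT} instead with $K=T^{5/7}M^{-3/14}$ and $P=M^{1/28}T^{3/14}X^{-\eta}$. All three terms are then at most $M^{10/7}T^{18/7}X^{2\eta}$. As $\eta$ is arbitrarily small, this gives the last assertion of the theorem. \qed

\begin{thebibliography}{99}
\bibitem{AS} A. Adolphson and S. Sperber, \emph{Exponential sums and Newton polyhedra: cohomology and estimates}, Ann. of Math. 130 (1989).
\bibitem{Bl} V. Blomer, \emph{Subconvexity for twisted $L$-functions on $GL(3)$}, Amer. J. Math. 134 (2012).
\bibitem{CIS} J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{Asymptotic large sieve}, arXiv:1105.1176.
\bibitem{DLY} A. Dasgupta, W. H. Leung and M. P. Young, \emph{The second moment of the $GL_3$ standard $L$-function on the critical line}, arXiv:2407.06962.
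\bibitem{DL} J. Denef and F. Loeser, \emph{Weights of exponential sums, intersection cohomology, and Newton polyhedra}, Invent. Math. 106 (1991).
\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{Bounds for automorphic $L$-functions}, Invent. Math. 112 (1993).
\bibitem{Ga} P. X. Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. 11 (1970).
\bibitem{Han} A. Han, \emph{Subconvexity for $GL(3)\times GL(2)$ $L$-functions in the $GL(2)$ spectral aspect}, arXiv:2612.09870.
\bibitem{HKS} M. Harun, S. Kumar and S. K. Singh, \emph{Hybrid subconvexity bound for $GL(3)\times GL(2)$ $L$-functions: $t$ and level aspect}, arXiv:2306.00775.
\bibitem{Hu} B. Huang, \emph{Uniform bounds for $GL(3)\times GL(2)$ $L$-functions}, arXiv:2104.13025.
\bibitem{Iw} H. Iwaniec, \emph{Fourier coefficients of modular forms of half-integral weight}, Invent. Math. 87 (1987).
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
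\bibitem{Kh} R. Khan, \emph{On the subconvexity problem for $GL(3)\times GL(2)$ $L$-functions}, arXiv:1107.2042.
\bibitem{Kim} H. H. Kim, \emph{Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$}, with Appendix 2 by H. H. Kim and P. Sarnak, J. Amer. Math. Soc. 16 (2003).
\bibitem{KMV} E. Kowalski, P. Michel and J. VanderKam, \emph{Rankin--Selberg $L$-functions in the level aspect}, Duke Math. J. 114 (2002).
\bibitem{Ku} S. Kumar, \emph{Subconvexity bound for $GL(3)\times GL(2)$ $L$-functions in $GL(2)$ spectral aspect}, arXiv:2007.05043.
\bibitem{KMS} S. Kumar, R. Munshi and S. K. Singh, \emph{Sub-convexity bound for $GL(3)\times GL(2)$ $L$-functions: hybrid level aspect}, arXiv:2103.03552.
\bibitem{LS} Y. Lin and Q. Sun, \emph{Analytic twists of $GL_3\times GL_2$ automorphic forms}, Int. Math. Res. Not. (2021).
\bibitem{MS} S. D. Miller and W. Schmid, \emph{Automorphic distributions, $L$-functions, and Voronoi summation for $GL(3)$}, Ann. of Math. 164 (2006).
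\bibitem{Mu} R. Munshi, \emph{Subconvexity for $GL(3)\times GL(2)$ $L$-functions in $t$-aspect}, arXiv:1810.00539.
\bibitem{Sh} P. Sharma, \emph{Subconvexity for $GL(3)\times GL(2)$ twists}, with an appendix by W. Sawin, arXiv:1906.09493.
\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton Univ. Press, 1993.
\end{thebibliography}
\end{document}
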